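\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\RP}{{\mathbb R}P}
\newcommand{\sys}{{\rm sys}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Hess}{{\rm Hess}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\numberwithin{equation}{section}

\title[Isosystolic Inequalities on Projective Spaces]
{Isosystolic Inequalities for Finsler Metrics on Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pu's sharp isosystolic inequality is proved for all Finsler metrics on the
projective plane, reversible or not. Its analogue on $\RP^n$ is shown to fail
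for every $n \geq 3$, even for reversible metrics that are $C^1$-close to the
round one. The same construction shows that flat discs of dimension three or
more need not minimize the Holmes-Thompson volume in normed spaces.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Pu proved in \cite{Pu} that, among Riemannian metrics of given area on the
projective plane, the shortest non-contractible loop is longest when the
curvature is constant. Let $\sys_1$ denote the length of this loop, let $\vol$
denote the Holmes-Thompson volume, and let $L_0$ be the round metric on $\RP^n$.
The natural extension of Pu's theorem to a Finsler metric $L$ is the inequality
\begin{equation}\label{Pu}
\frac{\sys_1^n(\RP^n,L)}{\vol(\RP^n,L)} \leq
\frac{\sys_1^n(\RP^n,L_0)}{\vol(\RP^n,L_0)} \ .
\end{equation}

\'Alvarez Paiva \cite{Alvarez} proved (\ref{Pu}) when $L$ is conformal to a
metric whose geodesic flow is symplectically conjugate to the round one, and
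when the flow of $L$ commutes with a periodic geodesic flow. He also proved it
to first order along deformations of a {\it Zoll metric,} that is, a metric whose
geodesics are all closed and of the same prime length. The perturbative result
was refined by \'Alvarez Paiva and Balacheff \cite{AB}, and Abbondandolo and
Benedetti \cite{Abbondandolo-Benedetti} established (\ref{Pu}) in a
$C^3$-neighborhood of every Zoll metric. Ivanov \cite{Ivanov} proved it for all
reversible metrics when $n = 2$.

Two problems were left. The first is the case of non-reversible metrics on
$\RP^2$, where symmetrization gives (\ref{Pu}) only up to a factor $3/2$ (see
Chaidez and Tanny \cite{Chaidez-Tanny} for a recent account). The second is the
conjecture of \'Alvarez Paiva, Balacheff, and Tzanev
\cite[Conjecture~II]{ABT} that (\ref{Pu}) holds for all reversible metrics in
every dimension. This paper settles both. In its first part we remove every
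hypothesis on the metric in dimension two.

\begin{theorem}\label{main:1}
Every Finsler metric $L$ on $\RP^2$, reversible or not, satisfies
$$
\frac{2}{\pi} \, \sys_1^2(\RP^2,L) \leq \vol(\RP^2,L) \ .
$$
Equality holds if and only if $L$ is Zoll.
\end{theorem}

Chaidez and Tanny \cite{Chaidez-Tanny} showed that this inequality implies
Viterbo's inequality for convex bodies in ${\mathbb C}^2$ that are invariant
under multiplication by $i$. Their result is therefore unconditional. Without
symmetry, Viterbo's inequality is false \cite{HKO}.

In the second part we show that in higher dimensions the volume of {\it any\/}
Finsler metric can be lowered without creating shortcuts.

\begin{theorem}\label{main:2}
Let $(M,L_0)$ be a closed Finsler manifold of dimension $n \geq 3$ and let
$U \subset M$ be open and non-empty. There are Finsler metrics $L$, arbitrarily
$C^1$-close to $L_0$, equal to $L_0$ outside a compact subset of $U$, and
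reversible if $L_0$ is, with the following two properties:
\begin{itemize}
\item $\vol(M,L) < \vol(M,L_0)$;
\item every curve $\gamma$ that is closed or has its endpoints outside $U$ is
homotopic, freely or with fixed endpoints respectively, to a curve whose
$L_0$-length is at most the $L$-length of $\gamma$.
\end{itemize}
In particular, if $M$ is not simply connected, $\sys_1(M,L) \geq \sys_1(M,L_0)$.
\end{theorem}

Thus (\ref{Pu}) fails for every $n \geq 3$, and the $C^3$ topology in the theorem
of Abbondandolo and Benedetti cannot be replaced by the $C^1$ topology. Moreover,
no smooth Finsler metric on a closed, non-simply connected manifold of dimension
at least three maximizes the ratio $\sys_1^n/\vol$. Away from the round metric,
the failure of (\ref{Pu}) is exponential in the dimension.

\begin{theorem}\label{main:3}
There is a constant $c < 1$ such that every closed, non-simply connected
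Riemannian manifold $(M,L_0)$ of dimension $n \geq 3$ carries a reversible
Finsler metric $L$ with
$$
\frac{\sys_1^n(M,L)}{\vol(M,L)} \geq
\frac{1}{c^{n}} \, \frac{\sys_1^n(M,L_0)}{\vol(M,L_0)} \ .
$$
\end{theorem}

Theorem~\ref{main:2} also gives a negative answer, for the Holmes-Thompson
volume, to Busemann's question of whether flat discs minimize volume in normed
spaces (see \cite[Question~4.1]{Ivanov:survey}). Burago and Ivanov
\cite{Burago-Ivanov} had shown that flat $2$-discs minimize among discs, but not
always among chains with real coefficients.

\begin{corollary}\label{discs}
For every $n \geq 3$ there is a flat $n$-disc in a finite-dimensional normed
space whose boundary spans a Lipschitz $n$-disc of smaller Holmes-Thompson volume.
\end{corollary}

We do not determine the optimal constant in (\ref{Pu}) for $n \geq 3$. Our
examples are not Riemannian, and the Riemannian case of (\ref{Pu}) is untouched
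by them. Nor do we decide the uniformization conjecture of \cite{Alvarez}.

\section{Finsler metrics and Hamiltonian systems}

This section fixes the conventions. A {\it Finsler metric\/} is a function
$L : TM \rightarrow [0,\infty)$ that is positively homogeneous of degree one,
smooth and positive off the zero section, and whose unit spheres are
quadratically convex. It is {\it reversible\/} if $L(-v) = L(v)$. The dual norms
define a Hamiltonian $H$ on $T^*M$. The {\it Holmes-Thompson volume\/} of an
$n$-dimensional Finsler manifold is the symplectic volume of $\{H \leq 1\}$
divided by the volume $\varepsilon_n$ of the Euclidean unit ball. In coordinates,
its density is
\begin{equation}\label{density}
\frac{1}{\varepsilon_n} \, |\{p : H(x,p) \leq 1\}| =
\pi^{-n/2} \int_{\R^n} e^{-H(x,p)^2} \, dp \ .
\end{equation}

The metric is determined by its unit cosphere bundle $\{H = 1\}$. Geodesics are
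the projections of the characteristics of this hypersurface, and the length of a
geodesic is the integral of the canonical $1$-form along its characteristic.

For a time-dependent Hamiltonian $K_s(\xi,\eta)$ on $\R^m \times \R^m$, defined for
$s$ in a compact interval, Hamilton's equations are
$\dot{\xi} = \partial_\eta K$ and $\dot{\eta} = -\partial_\xi K$. A
{\it closed orbit\/} is a solution on the whole interval that ends where it
starts. Its {\it action\/} is
$$
\int \eta \cdot d\xi - K_s \, ds \ .
$$
When $K$ is periodic in space, closed orbits are still required to close up in
$\R^{2m}$.

\section{Pu's theorem for non-reversible metrics}

As in \cite{Ivanov}, we cut the projective plane along a shortest
non-contractible loop and estimate the area of the resulting disc by means of its
boundary distances. The estimate is the following one, which does not require
reversibility.

\begin{proposition}[Ivanov, {\cite[Section 3]{Ivanov}}]\label{cyclic}
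Let $L$ be a Finsler metric on the oriented disc $D$, with distance function $d$.
If $x_i$, $i \in \Z/r\Z$, are points of $\partial D$ in positive cyclic order and
$f_i := d(x_i,\cdot)$, then
$$
2\pi \, \vol(D,L) \geq \sum_{i} \int_{\partial D} f_i \, df_{i+1} \ .
$$
\end{proposition}

For a reversible metric, all the boundary distances of the cut disc are known.
In general only half of them are. We shall encode the other half in a weighted
system of chords.

\begin{definition}
Fix an integer $N \geq 2$. A {\it chord\/} is a pair of integers $(j,i)$ with
$1 \leq i-j \leq N-1$, taken up to translation by $2N$. Its left and right
{\it ends\/} are the points $j + 1/2$ and $i + 1/2$ of the circle $\R/2N\Z$. Two
chords {\it interlace\/} if their four ends are distinct and alternate. Given
non-negative weights on the chords, we denote by
\begin{itemize}
\item $X(a,b)$, for integers $a \leq b \leq a+N$, the total weight of the chords
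with exactly one end on the arc $[a,b]$;
\item $I$ the sum, over ordered pairs of interlacing chords, of the product of
their weights;
\item $w_v$, for $1 \leq v \leq N$, the total weight of the chords whose right
end is congruent to $v + 1/2$ modulo $N$.
\end{itemize}
\end{definition}

The next lemma is a relative of Lins' theorem on graphs in the projective plane
\cite{Lins}. We prove it with a standard sorting-network argument.

\begin{lemma}\label{chords}
Suppose that $X(a,a+N) = k$ for every integer $a$, and that
\begin{equation}\label{polygons}
\sum_{e=1}^{r} X(a_{e-1} + n_e, \, a_e + n_e) \geq k
\end{equation}
whenever $a_0 \leq \cdots \leq a_r = a_0 + N$ are integers and
$n_e \in \{0,N\}$. Then
$$
I + \sum_{v=1}^N w_v^2 \geq k^2 \ .
$$
\end{lemma}

\begin{proof}
The hypotheses define a rational polyhedral cone of weights. By continuity and
scaling, it suffices to show that for integer weights
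\begin{equation}\label{integer}
I + \sum_v w_v(w_v - 1) \geq k(k-1) \ .
\end{equation}

Represent each chord $(j,i)$, and each of its translates by $2N\Z$, by as many
arcs in the upper half-plane as its weight. Take the arcs to be graphs over
$[j+1/2,i+1/2]$ with their ends on the axis. Slightly perturbed semicircles will
do, so that off the axis two arcs cross once if their ends alternate and are
disjoint otherwise. Add the images of these arcs under the glide reflection
$\Theta(a,y) = (a+N,-y)$. The result is a $\Theta$-invariant plane graph $\Gamma$
whose vertices are the ends and the crossings of the arcs.

Since $X(a,a+N) = k$, every vertical line that avoids the vertices meets $\Gamma$
in $k$ points. Hence each vertex has as many edges on its left as on its right.
Call this number $b$ the size of the vertex. The left side of (\ref{integer}) is
the sum of $b(b-1)$ over the vertices modulo $\Theta$.

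Call a curve {\it admissible\/} if its abscissa is non-decreasing and it avoids
the vertices. An admissible curve from a point $z \notin \Gamma$ to $\Theta(z)$
crosses $\Gamma$ at least $k$ times. To see this, extend it to a
$\Theta$-invariant curve in general position. This curve meets the axis. Between
two consecutive meetings it stays in one half-plane, where it must cross every
arc with exactly one end between the two meeting points. Rounding the meeting
points to the nearest integers, we obtain the bound from (\ref{polygons}).

Now fix a generic abscissa $a_*$ and label the edges over it $1,\dots,k$ from
bottom to top. Move the vertical line from $a_*$ to $a_* + N$. At each vertex,
pass the labels of the incoming edges to the outgoing ones, arranged in
decreasing order from bottom to top. A vertex of size $b$ creates at most
$b(b-1)/2$ inversions. So (\ref{integer}) follows if the final order is
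$k,\dots,1$.

Fix $1 \leq r < k$ and a point $z$ over $a_*$ between the labels $r$ and $r+1$.
The {\it cost\/} of a gap between edges on a vertical line is the number of
labels $\leq r$ above it plus the number of labels $> r$ below it. We claim that
every gap can be reached from $z$ by an admissible curve whose number of crossings
is at most the cost of the gap. Over $a_*$ a vertical segment does this. When the
line passes a vertex, only the gaps between two outgoing edges need attention, as
the others keep their cost. Because the outgoing labels are decreasing, either
all those below such a gap are $> r$, or all those above it are $\leq r$. In the
first case we reach the gap vertically from below the vertex, and in the second
case from above it. Each crossing raises the cost by exactly one, which proves
the claim.

The point $\Theta(z)$ lies in the gap over $a_*+N$ that has $r$ edges above it.
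This gap must have cost at least $k$, so the labels above it are $1,\dots,r$.
Since $r$ is arbitrary, the final order is $k,\dots,1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:1}]
Let $\ell := \sys_1(\RP^2,L)$. A non-contractible closed geodesic of length $\ell$
is simple, for otherwise it would split into two shorter loops, one of them
non-contractible. Cutting along it gives a disc $D$. Parameterize the boundary by
arclength as $x : \R/2\ell\Z \rightarrow \partial D$, in the direction of the
geodesic, and orient $D$ accordingly. The points $x(a)$ and $x(a+\ell)$ are
identified in $\RP^2$.

Let $d$ be the distance in $D$. For a large integer $N$ set $\lambda := \ell/N$ and
$$
f_i := d(x(i\lambda),\cdot) \ , \qquad \Delta(i,j) := f_i(x(j\lambda)) \ .
$$
The constants implicit in $O(\lambda)$ will depend only on $L$. The minimality of
$\ell$ gives
\begin{equation}\label{forward}
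\Delta(i,j) = (j-i)\lambda \qquad \mbox{for } 0 \leq j-i \leq N \ .
\end{equation}
For $a_e$ and $n_e$ as in Lemma~\ref{chords}, it also gives
\begin{equation}\label{backward}
\sum_{e=1}^r \Delta(a_e + n_e, \, a_{e-1} + n_e) \geq \ell \ .
\end{equation}
Indeed, the corresponding shortest paths join up in $\RP^2$ to a loop homotopic
to the reversed geodesic.

If $y,y',z,z'$ are boundary points in cyclic order, shortest paths from $y$ to $z$
and from $y'$ to $z'$ meet. Exchanging their final parts shows that
$$
d(y,z') + d(y',z) \leq d(y,z) + d(y',z') \ .
$$
Hence $f_{i+1} - f_i$ is non-decreasing along the boundary arc from
$x((i+1)\lambda)$ to $x(i\lambda + 2\ell)$. Its increments
$$
\mu(i,j) := \Delta(i+1,j+1) - \Delta(i,j+1) - \Delta(i+1,j) + \Delta(i,j)
$$
therefore satisfy
\begin{equation}\label{rows}
\mu(i,j) \geq 0 \ \mbox{ for } j \neq i \ , \qquad
\sum_{j \neq i} \mu(i,j) = \lambda + \Delta(i+1,i) = O(\lambda) \ ,
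\end{equation}
with indices in $\Z/2N\Z$. The total variation of $f_{i+1} - f_i$ on $\partial D$
is $O(\lambda)$, and the $f_i$ are uniformly Lipschitz. Since
$\int f_i \, df_{i+1} = \int f_i \, d(f_{i+1} - f_i)$,
Proposition~\ref{cyclic} yields
\begin{equation}\label{sum}
2\pi \, \vol(\RP^2,L) \geq \sum_{i,j \in \Z/2N\Z} \Delta(i,j)\mu(i,j) - O(\lambda) \ .
\end{equation}

Give the chord $(j,i)$ the weight $\mu(i,j)$. Choose $P : \Z \rightarrow \R$ with
$P(i+1) - P(i) = \Delta(i+1,i) - X(i,i+1)/2$. Then
\begin{equation}\label{Crofton}
\Delta(i,j) = \frac{1}{2} X(j,i) + P(i) - P(j) \qquad \mbox{for } 0 \leq i-j \leq N \ ,
\end{equation}
because the two sides agree for $i - j \in \{0,1\}$ and have the same mixed
differences $\mu(i,j)$ for $1 \leq i-j \leq N-1$.

By (\ref{forward}), $\Delta(a+N,a) = \ell$. Moreover, $X(a,a+N) = X(a+N,a+2N)$.
So (\ref{Crofton}) shows that $P(a+N) - P(a)$ is half of $P(a+2N) - P(a)$, which
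does not depend on $a$. It follows that for some constant $k$
$$
X(a,a+N) = k \quad \mbox{and} \quad P(a+N) - P(a) = \ell - k/2 \ .
$$
In particular, the increments of $P$ are $N$-periodic, and (\ref{backward}) turns
into (\ref{polygons}). By (\ref{rows}), each $w_v$ is $O(\lambda)$.
Lemma~\ref{chords} now gives
\begin{equation}\label{crossings}
I \geq k^2 - O(\lambda) \ .
\end{equation}

It remains to evaluate the sum in (\ref{sum}). The terms with $j = i$ vanish, and
by (\ref{forward}) so do those with $1 \leq j-i \leq N-1$. The other terms are of
two kinds.

For $j = i+N$ we have $\Delta(i,j) = \ell$. Let $W$ be the total weight of the
chords, so that $\sum_i X(i,i+1) = 2W$. By (\ref{rows}) and (\ref{Crofton}),
$$
\sum_i \mu(i,i+N) = \sum_i \big(\lambda + \Delta(i+1,i)\big) - W = 4\ell - k \ .
$$

The remaining terms are indexed by the chords, and we apply (\ref{Crofton}) to
them. Every chord that interlaces with $(j,i)$ is counted by $X(j,i)$, so
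$\sum \mu(i,j) X(j,i) \geq I$. Let $n(a)$ be the weight of the chords with
$j < a \leq i$. Then $n(a) + n(a+N) = X(a,a+N) = k$, and hence
$$
\sum \mu(i,j) \big(P(i) - P(j)\big) =
\sum_{a=1}^{2N} n(a) \big(P(a) - P(a-1)\big) = k(\ell - k/2) \ .
$$
Altogether, the sum in (\ref{sum}) is at least
$$
\ell(4\ell - k) + \frac{I}{2} + k(\ell - k/2) = 4\ell^2 + \frac{I - k^2}{2} \ .
$$
Using (\ref{crossings}) and letting $N \rightarrow \infty$, we obtain
$2\pi \, \vol(\RP^2,L) \geq 4\ell^2$.

Zoll metrics give equality by \cite[Theorem~6.1]{Alvarez}. For the converse we
follow the argument of \cite[Theorem~3.4]{AB}. The directions tangent to
non-contractible closed geodesics of length $\ell$ form a compact set. If it is not
the set of all directions, take a non-zero smooth function $\phi \geq 0$ of the
direction, supported in its complement, and set
$L_\epsilon := (1 - \epsilon\phi)L$. As $\epsilon \rightarrow 0$, the shortest
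non-contractible geodesics of $L_\epsilon$ subconverge in the $C^1$ topology to
those of $L$, so they eventually avoid the support of $\phi$. Then $L_\epsilon$ has
systole $\ell$ and smaller area than $L$, and the inequality for $L$ is strict.
\end{proof}

\section{A Hamiltonian system on the plane}

Theorem~\ref{main:2} rests on a Hamiltonian whose closed orbits have non-negative
action although its integral is positive. Hamiltonians of this kind are the source
of the contact forms with large systolic ratio of Abbondandolo, Bramham,
Hryniewicz, and Salom\~ao \cite{ABHS}. To obtain Finsler metrics we also need a
precise lower bound on the Hessian.

We begin with a composition of four shears of the $(x,y)$-plane. Let
$S(u) := \dist(u,\Z)^2$. For $0 < \epsilon < 1/16$, let $S_\epsilon$ be the
convolution of $S$ with a smooth, even probability density supported in
$[-\epsilon,\epsilon]$. Then $S_\epsilon'' \leq 2$, $|S_\epsilon - S| \leq \epsilon$,
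and the mean of $S_\epsilon$ is $1/12$. Set
$$
k_1 = k_3 := -\frac{1}{2} S_\epsilon(y) \ , \qquad
k_2 := -S_\epsilon(x) \ , \qquad k_4 := -S_\epsilon(x - 1/2) \ .
$$
The means of these four functions add up to $-1/4$. Consider the system that
follows $k_1$, $k_2$, $k_3$, $k_4$ in this order, each for unit time, and let
$\Psi$ be the resulting map of the plane.

\begin{lemma}\label{shears}
Every closed orbit of this system has action at least $1/4 - 3\epsilon$.
\end{lemma}

\begin{proof}
The proof is a discrete form of Clarke's dual action principle \cite{Clarke}. A
closed orbit runs around a possibly degenerate rectangle with successive vertices
$(x_0,y_0)$, $(x_1,y_0)$, $(x_1,y_1)$, $(x_0,y_1)$. Put $X := x_1 - x_0$,
$Y := y_0 - y_1$, and
$$
(u_1,u_2,u_3,u_4) := (y_0, \, x_1, \, y_1, \, x_0 - 1/2) \ .
$$
Hamilton's equations say that the numbers $S_\epsilon'(u_j)$ are $-2X$, $-Y$, $2X$,
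and $Y$. The action is
$$
A = XY + \frac{1}{2} S_\epsilon(u_1) + S_\epsilon(u_2) +
\frac{1}{2} S_\epsilon(u_3) + S_\epsilon(u_4) \ .
$$

Let $\beta(\sigma) := 1/4 - \dist(\sigma, \Z + 1/2)^2$. Given $u$, put
$\sigma := u - S_\epsilon'(u)/2$ and let $e$ be a nearest half-integer to $\sigma$.
Since $S_\epsilon'' \leq 2$,
$$
\frac{1}{4} - \epsilon \leq S_\epsilon(e) \leq
S_\epsilon(u) + S_\epsilon'(u)(e-u) + (e-u)^2 =
S_\epsilon(u) - \frac{S_\epsilon'(u)^2}{4} + (e-\sigma)^2 \ .
$$
That is, $S_\epsilon(u) \geq S_\epsilon'(u)^2/4 + \beta(\sigma) - \epsilon$. We apply
this to each $u_j$ and call $\sigma_j$ the corresponding value of $\sigma$. Then
$$
A + 3\epsilon \geq XY + X^2 + \frac{Y^2}{2} +
\frac{\beta(\sigma_1) + \beta(\sigma_3)}{2} + \beta(\sigma_2) + \beta(\sigma_4) \ .
$$
The differences $a := \sigma_1 - \sigma_3$ and $b := \sigma_2 - \sigma_4$ equal
$2X + Y$ and $X + Y + 1/2$. In terms of them, the right side becomes
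$$
\frac{a^2 + (2b - 1 - a)^2}{4} +
\frac{\beta(\sigma_1) + \beta(\sigma_3)}{2} + \beta(\sigma_2) + \beta(\sigma_4) \ .
$$

Regard this as a function of $(\sigma_1,\dots,\sigma_4) \in \R^4$. On $[j,j+1]$,
$j \in \Z$, we have $\beta(\sigma) = (\sigma - j)(j+1-\sigma)$, so all the terms
$\sigma_i^2$ cancel. The function is thus affine in each variable on every unit
cube of the lattice $\Z^4$, and its minimum on the cube is attained at a vertex.
At a vertex $\beta$ vanishes, while $a$ and $2b-1-a$ are integers of opposite
parity. The value there is at least $1/4$.
\end{proof}

The bound in the lemma balances the mean $-1/4$, up to $3\epsilon$. However, $\Psi$
is far from the identity. We can therefore raise the mean in a region that no
closed orbit visits, which is again the idea of \cite[Theorem~3.4]{AB}. From now
on $T := 20$.

\begin{proposition}\label{plane}
There are a constant $0 < \kappa < 1$ and a smooth, $\Z^2$-periodic Hamiltonian
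$K_s(x,y)$, $-T \leq s \leq T$, vanishing for $s$ near $\pm T$, such that
\begin{enumerate}
\item[(a)] $(1+s^2) \, \Hess K_s \geq -\kappa \, (4\,dx^2 + dy^2)$;
\item[(b)] every closed orbit has positive action;
\item[(c)] the integral $\bar{K}$ of $K$ over $[-T,T] \times [0,1]^2$ is positive.
\end{enumerate}
\end{proposition}

\begin{proof}
We have
$$
\int_{-T}^{T} \frac{ds}{1+s^2} = 2 \arctan 20 > 3 = 1 + \frac{1}{2} + 1 + \frac{1}{2} \ .
$$
So we can choose $\kappa < 1$ and smooth probability densities
$\phi_1,\dots,\phi_5$, supported in five consecutive disjoint subintervals of
$(-T,T)$, such that $(1+s^2)\phi_j \leq \kappa$ for $j = 1,3$ and
$(1+s^2)\phi_j \leq 2\kappa$ for $j = 2,4$.

The four shears move the point $(1/8,0)$ successively to $(1/8,0)$, $(1/8,1/4)$,
$(-1/8,1/4)$, and $(-1/8,1)$. Along the way $S_\epsilon'$ is evaluated only at
distance at least $1/8$ from $\Z + 1/2$, and near such points it agrees with $S'$.
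Hence there is a small open disc $B$ around $(1/8,0)$, independent of $\epsilon$,
with $\Psi(B) \cap B = \emptyset$.

Let $k_5 \geq 0$ be a non-zero, smooth, periodic function supported in $B + \Z^2$,
and so small in the $C^2$ norm that $\phi_5 k_5$ satisfies (a). Choose $\epsilon$
so that $4\epsilon$ is less than the mean of $k_5$, and set
$$
K_s := \sum_{j=1}^{4} \phi_j(s) \, k_j +
\phi_5(s) \Big( k_5 + \frac{1}{4} - 4\epsilon \Big) \ .
$$
Property (a) follows from $\Hess k_j \geq -dy^2$ for $j = 1,3$ and
$\Hess k_j \geq -2\,dx^2$ for $j = 2,4$. Property (c) follows from the choice of
$\epsilon$.

The flow of $k_5$ preserves each integer translate of $B$ and is the identity
elsewhere, whereas $\Psi$ moves each of these translates off itself. A closed
orbit of $K$ is therefore a closed orbit of the four shears that rests outside
$B + \Z^2$ during the fifth step. By Lemma~\ref{shears}, its action is at least
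$(1/4 - 3\epsilon) - (1/4 - 4\epsilon) = \epsilon$.
\end{proof}

We now place this system on a symplectic plane in $\R^{2m}$ and cut it off. This
is the only step that needs $m \geq 2$. Condition (a) below is the one that
preserves convexity in the momenta when the system is carried along by the motion
of a free particle.

\begin{proposition}\label{compact}
For every $m \geq 2$ there are a constant $\kappa' < 1$ and a smooth Hamiltonian
$G_s(\xi,\eta)$ with compact support in $(-T,T) \times \R^m \times \R^m$ such that
\begin{enumerate}
\item[(a)] at every point, the value of the quadratic form $\Hess G_s$ on the
vector $(-sv,v)$ is at least $-\kappa'|v|^2$, for all $v \in \R^m$;
\item[(b)] every closed orbit has non-negative action;
\item[(c)] the integral of $G$ is positive.
\end{enumerate}
\end{proposition}

\begin{proof}
The functions
$$
x = \frac{\xi_1 - \eta_2}{2} \ , \quad y = \xi_2 + \eta_1 \ , \quad
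x' = \frac{\xi_2 - \eta_1}{2} \ , \quad y' = \xi_1 + \eta_2 \ ,
$$
together with $\xi_j,\eta_j$ for $j \geq 3$, are canonical coordinates. We regard
$K_s(x,y)$ as a Hamiltonian on $\R^{2m}$. Its closed orbits are those of
Proposition~\ref{plane} with the other coordinates held constant, and they have the
same actions. On the vector $(-sv,v)$ we have
$$
4x^2 + y^2 = (sv_1 + v_2)^2 + (v_1 - sv_2)^2 \leq (1+s^2)|v|^2 \ ,
$$
so $K$ satisfies (a) with the constant $\kappa$.

The orbits of the Hamiltonians $\rho K$, $0 \leq \rho \leq 1$, have uniformly
bounded speed. Hence there is a constant $C > 0$ such that all their closed orbits
have action greater than $-C$. Choose compactly supported smooth functions
$\chi,\psi : \R^{2m} \rightarrow [0,1]$ such that $\chi = 1$ on the closed unit
ball, $\psi = 1$ on the rest of the support of $\chi$, and
$\bar{K} \int \chi > C \int \psi$. This is possible because $\psi$ can be supported
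in a thin shell. Writing $w = (\xi,\eta)$, set
$$
G_s(w) := \chi(w/R) \, K_s(x,y) - C \, \phi_5(s) \, \psi(w/R) \ .
$$
We show that a large $R$ will do. The Hessian of $G_s$ is
$\chi \, \Hess K_s + O(1/R)$, which gives (a). By periodicity, $R^{-2m} \int G$
tends to $\bar{K} \int \chi - C \int \psi$, which gives (c).

Suppose that (b) fails for a sequence $R_i \rightarrow \infty$, and let $w_i$ be
closed orbits of negative action. They lie in the support of the Hamiltonian and
have bounded speed. After passing to a subsequence, $w_i/R_i$ converges uniformly
to a point $a$.

Assume first that $a$ is not in the support of $\chi$. For large $i$, up to a
change of time, $w_i$ is an orbit of period one of an autonomous vector field with
Lipschitz constant $O(R_i^{-2})$. Such an orbit is constant, since its velocity has
mean zero and oscillation at most $O(R_i^{-2})$ times its maximum. The action is
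then $C\psi \geq 0$, a contradiction.

Assume now that $a$ is in the support of $\chi$. Translate each $w_i$ into a fixed
bounded set by a vector whose $x$ and $y$ coordinates are integers. A subsequence
converges in $C^1$ to a closed orbit of $\chi(a)K$. If $A$ is the action of this
limit, the actions of the $w_i$ tend to $A + C\psi(a)$. Either $\chi(a) = 1$ and
$A > 0$, or $\psi(a) = 1$ and $A + C > 0$. In both cases the limit is positive,
which is again a contradiction.
\end{proof}

\section{Finsler metrics of smaller volume}

In this section we prove Theorem~\ref{main:2} by inserting a rescaled copy of $G$
along a short geodesic arc. Let $n = m+1$.

Choose coordinates $(t,q) \in \R \times \R^m$ on a ball in $U$ such that the
$t$-axis is a unit-speed geodesic of $L_0$ whose velocity has Legendre transform
$dt$. Write covectors as $p_0 \, dt + p \cdot dq$. Near the lift of the axis, the
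unit cosphere bundle of $L_0$ is a graph
$$
p_0 = -h_0(t,q,p) \ ,
$$
and the unit codisc bundle lies below it. The matrix $\partial_p^2 h_0$ is positive
definite. After a linear change of $q$, it is the identity at the origin.

On this graph the characteristics, parameterized by $t$, are the orbits of the
Hamiltonian $h_0$, and length is the integral of $p \cdot dq - h_0 \, dt$. Let
$\Phi_t$ be the local flow of $h_0$ from time $0$ to time $t$. It fixes the origin,
and the linearized equations give
\begin{equation}\label{linear}
D\Phi_t^{-1}(0) \, (0,v) = \big(-tv + O(t^2)|v|, \ v + O(t)|v|\big) \ .
\end{equation}
For small positive numbers $\tau$ and $\delta$, define
$$
g_t(\xi,\eta) := \delta^2 \, G_{t/\tau}\Big(\frac{\xi}{\tau\delta},
\frac{\eta}{\delta}\Big) \ , \qquad
h := h_0 + g_t \circ \Phi_t^{-1} \ .
$$
The number $\tau$ is chosen first and $\delta$ afterwards. The closed orbits of $g$
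on $[-\tau T,\tau T]$ are rescaled closed orbits of $G$, with the action multiplied
by $\tau\delta^2$. So their actions are non-negative.

\begin{lemma}\label{metric}
If $\tau$ and then $\delta$ are small enough, replacing the graph of $-h_0$ by that
of $-h$ gives the unit cosphere bundle of a Finsler metric $L$ of smaller volume.
This metric tends to $L_0$ in the $C^1$ topology as $\delta \rightarrow 0$.
\end{lemma}

If $L_0$ is reversible, we also make the symmetric replacement near $-dt$, so that
$L$ is reversible. The lemma and its proof apply equally to this case.

\begin{proof}
For fixed $\tau$, the function $h - h_0$ is supported where $|t| < \tau T$ and
$(q,p) = O(\delta)$, and its $C^1$ norm is $O(\delta)$. Put $s = t/\tau$. By
(\ref{linear}) and Proposition~\ref{compact}(a), on this support and for $|v| = 1$,
\begin{align*}
\partial_p^2 h \, (v,v) & = 1 + \Hess G_s \, (-sv,v) + O(\tau) + O_\tau(\delta) \\
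& \geq 1 - \kappa' + O(\tau) + O_\tau(\delta) \ .
\end{align*}
Here $\Hess G_s \, (-sv,v)$ is the value of the quadratic form on the vector
$(-sv,v)$. The right side is positive for small $\tau$ and $\delta$, so the new
cospheres are quadratically convex.

The Hamiltonian $H$ of $L$ converges in $C^1$ to that of $L_0$. So does $L$ itself:
at a unit vector, its fiber derivative is the supporting covector, and its
derivative in the base is minus that of $H$ at this covector. Finally, since
$\Phi_t$ preserves volume, each replacement lowers the volume of the codisc bundle
by $\int g > 0$.
\end{proof}

A curve $(q(t),p(t))$ is an orbit of $h$ if and only if
$w(t) := \Phi_t^{-1}(q(t),p(t))$ is an orbit of $g$. The flow of $g$ preserves a
ball of radius $O(\delta)$ that contains its support. Hence a characteristic of $L$
that meets the modified part of the graph stays $O(\delta)$-close to the lift of
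the axis for $|t| \leq \tau T$. We call the corresponding geodesic arc, from
$t = -\tau T$ to $t = \tau T$, a {\it crossing.} In the reversible case there are
also reversed crossings. Outside these arcs, the geodesics of $L$ are geodesics of
$L_0$ and have the same length for both metrics.

Let $d$ and $d_0$ be the distance functions of $L$ and $L_0$. Take $\tau$ so small
that the segment $|t| \leq 5\tau T$ of the axis lies in the coordinate ball and is
the unique shortest $L_0$-path between its ends. Let $\Sigma_\pm$ be small closed
discs around the axis in the hyperplanes $t = \pm\tau T$, independent of $\delta$.
If they are small enough, $d_0$ is smooth on $\Sigma_- \times \Sigma_+$, is less than
$3\tau T$ there, and is realized by orbits of $h_0$ inside the coordinate ball.

\begin{lemma}\label{distance}
If $\delta$ is small enough, $d \geq d_0$ on $\Sigma_- \times \Sigma_+$.
\end{lemma}

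\begin{proof}
Suppose that $d - d_0$ has a negative minimum at $(z_-,z_+)$. Let $\gamma$ and
$\gamma_0$ be shortest geodesics from $z_-$ to $z_+$ for $L$ and $L_0$. The lift of
$\gamma$ meets the modified part of the cosphere bundle, since otherwise $\gamma$
would have $L_0$-length $d(z_-,z_+) < d_0(z_-,z_+)$. As $\gamma$ is shorter than
$3\tau T$, it stays $O(\delta)$-close to the axis and $t$ is strictly monotone along
it. It runs from $\Sigma_-$ to $\Sigma_+$, so it is a crossing. In particular,
$z_\pm$ are interior points of $\Sigma_\pm$.

When the ends of $\gamma$ are moved inside $\Sigma_\pm$, its $L$-length minus the
$d_0$-distance of its ends cannot decrease. By the first variation formula,
$\gamma$ and $\gamma_0$ have the same momenta $p$ at $t = \pm\tau T$. The curve
$w(t)$ associated to $\gamma_0$ is constant, so the one associated to $\gamma$ is a
closed orbit of $g$.

The map $(t,w) \mapsto (t,\Phi_t(w))$ pulls $p \cdot dq - h_0 \, dt$ back to
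$\eta \cdot d\xi$ plus an exact form. Consequently, the $L$-length of $\gamma$ is the
$L_0$-length of $\gamma_0$ plus the action of this closed orbit. That action is
non-negative, which contradicts $d(z_-,z_+) < d_0(z_-,z_+)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:2}]
In view of Lemma~\ref{metric}, only the statement about curves is left. We may
replace $\gamma$ by an $L$-shortest curve in its homotopy class, which is constant
or a geodesic. Since $\gamma$ is closed or has its ends outside $U$, it consists of
finitely many crossings, possibly reversed, and of arcs on which the two lengths
agree. Replace each crossing by the shortest $L_0$-geodesic with the same ends.
This takes place inside the coordinate ball and does not change the homotopy class.
By Lemma~\ref{distance}, the $L_0$-length of the new curve is at most the
$L$-length of $\gamma$.
\end{proof}

\section{Isosystolic inequalities in higher dimensions}

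The conjecture in \cite{ABT} also has a weaker form, in which contractible closed
geodesics are allowed. This form fails as well.

\begin{corollary}
For every $n \geq 3$ there is a reversible Finsler metric on $\RP^n$ whose closed
geodesics all have length at least $\pi$, and whose volume is less than that of the
round metric of curvature one.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main:2} to the round metric. Non-contractible closed geodesics
of $L$ have length at least $\pi$. Suppose that contractible closed geodesics of
length less than $\pi$ exist for a sequence $\delta \rightarrow 0$. They are not
round geodesics, so each contains a crossing, possibly reversed, and their lengths
are bounded away from zero. The Hamiltonian vector fields converge uniformly. Hence
a subsequence converges to a contractible closed geodesic of the round metric of
length at most $\pi$, and there is no such geodesic.
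\end{proof}

\begin{proof}[Proof of Corollary~\ref{discs}]
Apply Theorem~\ref{main:2} to the flat torus $\R^n/\Z^n$, with $U$ contained in a
small closed Euclidean ball $D$, and lift $L$ to $\R^n$. Then
$\vol(D,L) < |D|$, and $d(z,z') \geq |z - z'|$ for $z,z' \in \partial D$.

Given unit vectors $e_1,\dots,e_N$ that span $\R^n$, define
$f : D \rightarrow \ell_\infty^N$ by
$$
f_i(z) := \min_{z' \in \partial D} \big( e_i \cdot z' + d(z',z) \big) \ .
$$
On $\partial D$, the map $f$ agrees with the linear map $z \mapsto (e_i \cdot z)_i$.
The covectors $\pm df_i$ lie in the unit codisc bundle of $L$ almost everywhere, so
the Holmes-Thompson volume of $f$ satisfies
$$
\frac{1}{\varepsilon_n} \int_D |{\rm conv}\{\pm df_i\}| \leq \vol(D,L) \ .
$$
The flat disc with the same boundary has volume
$|D| \, |{\rm conv}\{\pm e_i\}|/\varepsilon_n$. This exceeds $\vol(D,L)$ once the
$e_i$ are sufficiently dense in the unit sphere.
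\end{proof}

For Theorem~\ref{main:3}, we first multiply the gain by taking products and then
spread it over the manifold.

\begin{lemma}\label{periodic}
There is a constant $c < 1$ such that, for every $n \geq 3$, there is a reversible,
$\Z^n$-periodic Finsler metric $L_1$ on $\R^n$ with the following properties. The
volume $\theta_n$ of the unit cube is less than $c^n$, and the distance from $z$ to
$z'$ is at least $|z - z'| - C_n$ for some constant $C_n$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{main:2} to $\R^3/\Z^3$, with $U$ a small ball, and lift the
metric to $\R^3$. We obtain a periodic metric $L$ for which the unit cube has volume
$\theta < 1$ and $d(z,z') \geq |z - z'| - C$. Write $n = 3k + r$ with
$0 \leq r \leq 2$, and on $(\R^3)^k \times \R^r$ consider
$$
L'(z,v) := \Big( \sum_{i=1}^k L(z_i,v_i)^2 + |v_{k+1}|^2 \Big)^{1/2} \ .
$$
The square of the dual norm splits in the same way, so by (\ref{density}) the unit
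cube has volume $\theta^k$. By Minkowski's inequality, a curve from $z$ to $z'$ has
length at least $|z - z'| - C\sqrt{k}$.

Set $c := \theta^{1/6}$. Since $k > n/6$, we have $\theta^k < c^n$. The metric $L'$
is only continuous, so we take for $L_1$ a smooth, reversible, periodic Finsler
metric with $L' \leq L_1 \leq (1+\epsilon)L'$ and $\epsilon$ small. To obtain it,
mollify $L'$ in $z$, average it over linear maps of $v$ close to the identity, add
a small multiple of $|v|$, and rescale.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:3}]
Fix $0 < \epsilon < 1$. By Vitali's covering theorem, there are finitely many
disjoint closed coordinate cubes that cover all of $M$ but a set of volume
$\epsilon$, and on each of which $|v| \leq L_0(v) \leq (1+\epsilon)|v|$. We modify
$L_0$ in each such cube $Q$.

Choose concentric closed cubes $Q_1 \subset Q_2 \subset Q_3 \subset Q$, each in the
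interior of the next. Let $\chi,\psi : Q \rightarrow [0,1]$ be smooth functions such
that $\chi = 1$ on $Q_2$, $\chi$ is supported in $Q_3$, $\psi = 1$ on
$Q_3 \setminus Q_1$, and $\psi$ vanishes near $\partial Q$. We can arrange that
$Q \setminus Q_1$ and the support of $\psi$ lie in a collar of $\partial Q$ as thin
as we please. For a large integer $N$, set
$$
L(z,v) := (1+\epsilon) \, \chi(z) \, L_1(Nz,v) + (1 - \chi(z)) \, L_0(z,v) +
2\psi(z)|v| \ .
$$
This defines a reversible Finsler metric on $M$, and $L \geq L_0$ outside the cubes
$Q_1$.

Let $\rho$ be the Euclidean distance from $Q_1$ to $\partial Q_2$. An arc in $Q_2$
that meets $Q_1$ and has ends $z,z' \in \partial Q_2$ has $L$-length at least
$$
(1+\epsilon)\big(|z - z'| - C_n/N\big) + 4\rho \ .
$$
For large $N$ this exceeds the $L_0$-length of the segment from $z$ to $z'$. In a
non-contractible closed curve, replace each maximal arc of this kind by its
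segment. The homotopy class does not change, and we conclude that
$\sys_1(M,L) \geq \sys_1(M,L_0)$.

On the collar, $L$ is bounded by a multiple of $|v|$ that depends neither on $N$ nor
on the width of the collar. Off the collar, the mean volume density of $L$ tends to
$(1+\epsilon)^n \theta_n$ as $N \rightarrow \infty$. Taking thin collars and then $N$
large, we obtain
$$
\vol(M,L) \leq (1+\epsilon)^n \, \theta_n \, \vol(M,L_0) + 2\epsilon \ .
$$
For small $\epsilon$ the right side is less than $c^n \, \vol(M,L_0)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abbondandolo-Benedetti}
A. Abbondandolo and G. Benedetti,
{\it On the local systolic optimality of Zoll contact forms,}
Geom. Funct. Anal. {\bf 33} (2023), 299--363.

\bibitem{ABHS}
A. Abbondandolo, B. Bramham, U.L. Hryniewicz, and P.A.S. Salom\~ao,
{\it Sharp systolic inequalities for Reeb flows on the three-sphere,}
Invent. Math. {\bf 211} (2018), 687--778.

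\bibitem{Alvarez}
J.C. \'Alvarez Paiva,
{\it Dual mixed volumes and isosystolic inequalities,}
arXiv:math/0408415.

\bibitem{AB}
J.C. \'Alvarez Paiva and F. Balacheff,
{\it Contact geometry and isosystolic inequalities,}
Geom. Funct. Anal. {\bf 24} (2014), 648--669.

\bibitem{ABT}
J.C. \'Alvarez Paiva, F. Balacheff, and K. Tzanev,
{\it Isosystolic inequalities for optical hypersurfaces,}
Adv. Math. {\bf 301} (2016), 934--972.

\bibitem{Burago-Ivanov}
D. Burago and S. Ivanov,
{\it On asymptotic volume of Finsler tori, minimal surfaces in normed spaces, and
symplectic filling volume,}
Ann. of Math. {\bf 156} (2002), 891--914.

\bibitem{Chaidez-Tanny}
J. Chaidez and S. Tanny,
{\it The Pu inequality and the Viterbo conjecture with finite symmetry,}
arXiv:2610.31906.

\bibitem{Clarke}
F.H. Clarke,
{\it A classical variational principle for periodic Hamiltonian trajectories,}
Proc. Amer. Math. Soc. {\bf 76} (1979), 186--188.

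\bibitem{HKO}
P. Haim-Kislev and Y. Ostrover,
{\it A counterexample to Viterbo's conjecture,}
arXiv:2405.16513.

\bibitem{Ivanov}
S. Ivanov,
{\it Filling minimality of Finslerian 2-discs,}
Proc. Steklov Inst. Math. {\bf 273} (2011), 176--190; arXiv:0910.2257.

\bibitem{Ivanov:survey}
S. Ivanov,
{\it Volume comparison via boundary distances,}
Proceedings of the International Congress of Mathematicians, Hyderabad, 2010;
arXiv:1004.2505.

\bibitem{Lins}
S. Lins,
{\it A minimax theorem on circuits in projective graphs,}
J. Combin. Theory Ser. B {\bf 30} (1981), 253--262.

\bibitem{Pu}
P.M. Pu,
{\it Some inequalities in certain nonorientable Riemannian manifolds,}
Pacific J. Math. {\bf 2} (1952), 55--71.

\end{thebibliography}

\end{document}
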